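\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Rigid simple Lie algebras and group schemes]{Rigid simple Lie algebras and simple finite group schemes in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinitesimally rigid simple Lie algebras, and the infinitesimally rigid non-commutative simple finite group schemes, over an algebraically closed field of any characteristic $p>0$, including $p=2$ and $p=3$.
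\end{abstract}

\maketitle

\section{Introduction}

The finite-dimensional simple Lie algebras over an algebraically closed field of characteristic $p\geq 5$ are of classical, Cartan or Melikian type (see \cite{PS}). For $p=2$ and $p=3$ there are many further examples, and no classification is available.

In this paper we determine, for every $p$, which simple Lie algebras $L$ are \emph{rigid}. By this we mean that $L$ has no non-trivial infinitesimal deformation, that is $H^2(L,L)=0$. For the classical algebras the answer is due to Rudakov \cite{RUD} if $p\geq 5$, to Kostrikin \cite{KOS} and Kuznetsov--Chebochko \cite{KC} if $p=3$, and to Chebochko \cite{CHE1} if $p=2$. The non-classical algebras have been treated one family at a time. Viviani computed $H^2(L,L)$ for the restricted ones in characteristic $p\geq 5$ and found that it never vanishes (see the survey \cite{VIV2}). Bouarroudj, Grozman and Leites \cite{BGL} computed it for many of the known examples in small characteristic. For $p=2,3$, such computations cannot exclude a rigid algebra among those not yet discovered.

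Our main result does exclude it. We write $W(n)$ for the Witt--Jacobson algebra of rank $n$, and refer to Section 2 for the remaining notation.

\begin{theo}\label{main}
Let $L$ be a simple Lie algebra and let $h=\dim H^2(L,L)$.
\begin{itemize}
\item[(a)] If $L$ is not classical, then $\Der L$ embeds into $W(h)$. In particular $\dim L\leq hp^h$.
\item[(b)] $L$ is rigid if and only if it is classical and its type is not one of the following:
\[
C_2\quad (p=3);\qquad A_3,\ A_5,\ D_6,\ E_7,\ D_l \text{ with } l\geq 5 \text{ odd}\quad (p=2).
\]
\end{itemize}
\end{theo}

The bound in (a) is attained by $W(n)$ for $p\geq 5$, since then $h=n$ by \cite{VIV1}.

The non-commutative simple finite group schemes are the constant ones, which are \'etale and hence rigid, and the connected group schemes $G_L$ attached to the simple Lie algebras $L$ (see \cite{VIV3}). For the latter the list of exceptions turns out to be finite.

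\begin{theo}\label{groups}
Let $L$ be a simple Lie algebra and let $t$ be the dimension of the space of infinitesimal deformations of $G_L$.
\begin{itemize}
\item[(a)] If $L$ is not classical, then $\Der L$ embeds into $W(t)$.
\item[(b)] $G_L$ is rigid, that is $t=0$, if and only if $L$ is classical and its type is not one of the following:
\[
C_2\quad (p=3);\qquad A_5,\ D_6,\ E_7\quad (p=2).
\]
\end{itemize}
\end{theo}

The proofs do not use the classification for $p\geq 5$. They rest on the subalgebra of $\Der L$ formed by the derivations that are tangent to the algebraic group of automorphisms of $L$. Gerstenhaber \cite{GER} showed that the obstructions to integrating a derivation lie in $H^2(L,L)$. Accordingly, we bound the codimension of this subalgebra by $h$ and by $t$, and we prove that it contains a non-zero ideal only if $L$ is classical. This also gives the converse of a recent theorem of Kochetov and Yadav \cite{KY} (see Corollary \ref{smooth}). We do not treat the weaker notion of rigidity that only requires $L$ to have an open orbit in the variety of Lie brackets.

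Section 2 collects the notation and the known results that we use. In Section 3 we divide the proof into four steps and deduce the two theorems from them. Sections 4 to 7 contain one step each.

\section{Notations}

Throughout, $F$ is an algebraically closed field of characteristic $p>0$, Lie algebras are finite-dimensional, and $F[\tau]$ is the ring of dual numbers ($\tau^2=0$). We put
\[
W(n)=\Der F[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).
\]
Thus $\dim W(n)=np^n$, $W(0)=0$, and $W(n)$ embeds into $W(m)$ for $n\leq m$.

\subsection{Classical simple Lie algebras}

Given a root system $\Phi$ with root lattice $Q$, let $\g(\Phi)$ be its Chevalley algebra over $F$. It is the Lie algebra of the simply connected group of type $\Phi$. It is spanned by the root vectors $e_\delta$ and the elements $h_\delta=[e_\delta,e_{-\delta}]$, for $\delta\in\Phi$.

We call an irreducible $\Phi$ \emph{special} if $p=2$ and $\Phi$ is of type $B_l$, $C_l$ ($l\geq 2$) or $F_4$, or if $p=3$ and $\Phi$ is of type $G_2$. Suppose that $\Phi$ is irreducible and not special, and that $(\Phi,p)\neq (A_1,2)$. Then the center of $\g(\Phi)$ is the common kernel of the roots in the span of the $h_\delta$, and the quotient $L(\Phi)$ of $\g(\Phi)$ by its center is simple (see \cite{STE}). These are the \emph{classical} simple Lie algebras. For $p=2$ one has $L(G_2)\cong L(A_3)=L(D_3)$, and we regard this algebra as being of type $A_3$.

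The algebra $L(\Phi)$ is restricted, with $e_\delta^{[p]}=0$ and $h_\delta^{[p]}=h_\delta$. It is graded by $Q$, and so are its spaces of cochains. We call the degree of a homogeneous element its \emph{weight}.

\begin{theo}[\cite{RUD,KOS,KC,CHE1}]\label{known}
Let $L$ be classical. Then $H^2(L,L)\neq 0$ exactly for the types listed in Theorem \ref{main}(b). If $p=2$, this space has dimension $20$ in type $A_3$, and dimension $2l$ in type $D_l$ with $l\geq 5$ odd.
\end{theo}

\subsection{Automorphisms}

Let $L$ be any simple Lie algebra. We identify it with the ideal $\ad L$ of $\Der L$. Since $[D,\ad x]=\ad D(x)$, any subspace $J\subset\Der L$ satisfies
\begin{equation}\label{socle}
J\neq 0 \ \text{ and }\ [J,L]\subset J\quad\Longrightarrow\quad L\subset J.
\end{equation}
The automorphism group scheme $\Aut(L)$ has Lie algebra $\Der L$. Let $H$ be the identity component of $\Aut(L)_{\rm red}$. It is a smooth closed subgroup of $\GL(L)$, and $\h=\Lie H$ is a restricted subalgebra of $\Der L$. We put
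\[
n(L)=\dim(\Der L/\h)=\dim\Der L-\dim\Aut(L).
\]

\subsection{Simple finite group schemes}

Over any commutative $F$-algebra, the functor $\Lie$ is an equivalence between finite locally free group schemes of height at most one and restricted Lie algebras that are locally free of finite rank (see \cite[\S 7]{SGA}).

For $L$ simple, let $L_p$ be the restricted subalgebra of $\Der L$ generated by $L$, so that $[L_p,L_p]=L$. We denote by $G_L$ the group scheme of height one with Lie algebra $L_p$. The map $L\mapsto G_L$ is a bijection from the isomorphism classes of simple Lie algebras to those of connected non-commutative simple finite group schemes (see \cite{VIV3}).

An \emph{infinitesimal deformation} of $G_L$ is a finite flat group scheme over $F[\tau]$, together with an identification of its closed fiber with $G_L$.

\subsection{Restricted cocycles}

Now let $L$ be classical. For $\varphi\in Z^2(L,L)$, let $L_\varphi$ be the module $L\otimes F[\tau]$ with the bracket $[-,-]+\tau\varphi$, and let $\ad_\varphi$ be its adjoint representation. This representation is faithful because $L$ has no center. For $x\in L$, the equation
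\[
(\ad_\varphi x)^p=\ad_\varphi(x^{[p]})+\tau D^\varphi_x
\]
defines a derivation $D_x^\varphi$ of $L$, which depends linearly on $\varphi$ (compare \cite{HOC}). Writing $\varphi_x=\varphi(x,-)$, we have
\begin{equation}\label{obs}
D^\varphi_x=[\ad x,\varphi_x]+\varphi_{x^{[2]}}\qquad\text{if } p=2.
\end{equation}

We call $\varphi$ \emph{restricted} if $L_\varphi$ admits a $p$-mapping, that is if $\ad_\varphi(L_\varphi)$ is closed under $p$-th powers. By Jacobson's formula, this holds if and only if $D_x^\varphi$ is inner for all $x$ in a spanning set of $L$. Hence the restricted cocycles form a subspace $Z^2_*\subset Z^2=Z^2(L,L)$. It contains the coboundaries $B^2$ and is stable under the automorphisms of $L$. We put $H^2_*(L,L)=Z^2_*/B^2$.

Suppose that $x$ is one of the $e_\delta$ or $h_\delta$ and has weight $\lambda$. Then
\begin{equation}\label{weight}
\varphi \text{ has weight }\nu\quad\Longrightarrow\quad D_x^\varphi\text{ has weight }\nu+p\lambda.
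\end{equation}
The inner derivations form a graded subspace of $\End(L)$, and therefore $Z^2_*$ is a graded subspace of $Z^2$.

\section{Strategy of the proof of the main theorems}

The first three steps concern an arbitrary simple Lie algebra $L$. The last one concerns the classical algebras.

\smallskip
\underline{STEP I}: In Proposition \ref{bound} we show that
\[
n(L)\leq h\qquad\text{and}\qquad n(L)\leq t.
\]

\underline{STEP II}: In Proposition \ref{recognition} we show that
\[
L\subset\h\quad\Longrightarrow\quad L\text{ is classical}.
\]

\underline{STEP III}: In Proposition \ref{embedding} we show that
\[
L\not\subset\h\quad\Longrightarrow\quad \Der L\text{ embeds into }W(n(L)).
\]

\underline{STEP IV}: In Proposition \ref{classicalgroups} we determine the classical $L$ for which $G_L$ is rigid.

\smallskip
If $L$ is not classical, Steps II and III embed $\Der L$ into $W(n(L))$. Step I then gives part (a) of both theorems. As $W(0)=0$, it follows that neither $L$ nor $G_L$ is rigid. Theorem \ref{main}(b) is thereby reduced to Theorem \ref{known}, and Theorem \ref{groups}(b) to Step IV.

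Step II has the following further consequence.

\begin{cor}\label{smooth}
A simple Lie algebra is classical if and only if its automorphism group scheme is smooth.
\end{cor}
\begin{proof}
Smoothness for the classical algebras is \cite[Theorem 6.8]{KY}. Conversely, if $\Aut(L)$ is smooth then $\h=\Der L$ contains $L$, and Proposition \ref{recognition} applies.
\end{proof}

\section{Step I: A lower bound for the space of deformations}

In this section we use the orbit argument of Nijenhuis and Richardson \cite{NR}, keeping track of the inseparability of the orbit map.

\begin{lem}\label{orbit}
Let $\GL(V)$ act on an $F$-scheme $Y$ of finite type. Let $y\in Y(F)$, let $S$ be its scheme-theoretic stabilizer, and let $B\subset T_yY$ be the image of the differential of the orbit map. Then
\[
\dim (T_yY/B)\geq\dim\Lie S-\dim S.
\]
\end{lem}
\begin{proof}
The orbit of $y$ is a locally closed subvariety of $Y$, so $\dim T_yY\geq\dim\GL(V)-\dim S$. The differential of the orbit map has kernel $\Lie S$, so $\dim B=\dim\GL(V)-\dim\Lie S$.
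\end{proof}

\begin{pro}\label{bound}
For every simple Lie algebra $L$ we have $n(L)\leq h$ and $n(L)\leq t$.
\end{pro}
\begin{proof}
Let $Y$ be the scheme of Lie brackets on the vector space $L$, and let $y$ be the given bracket. Then $T_yY=Z^2(L,L)$, $B=B^2(L,L)$ and $S=\Aut(L)$. The Lemma gives the first inequality.

Next, let $Y$ be the scheme of commutative Hopf algebra structures on the vector space $F[G_L]$, and let $y$ be the given structure. A flat $F[\tau]$-module is free, so $T_yY/B$ is the space of infinitesimal deformations of $G_L$. The stabilizer $S$ is the automorphism group scheme of $G_L$, or equivalently of the restricted Lie algebra $L_p$. It is enough to check that $S\cong\Aut(L)$.

Let $R$ be a commutative $F$-algebra. An automorphism of $L_p\otimes R$ preserves the derived algebra $L\otimes R$. Conversely, an automorphism of $L\otimes R$ acts by conjugation on $\Der L\otimes R$. It preserves the restricted $R$-subalgebra generated by $L\otimes R$, which is $L_p\otimes R$. The two constructions are mutually inverse, because $L_p\otimes R$ acts faithfully on $L\otimes R$.
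\end{proof}

\section{Step II: Recognition of the classical algebras}

We now consider the case in which all the inner derivations are tangent to the algebraic group $H$.

\begin{pro}\label{recognition}
If $L\subset\h$, then $L$ is classical.
\end{pro}
\begin{proof}
An $H$-stable subspace of $L$ is $\h$-stable, hence an ideal. So $L$ is a faithful irreducible $H$-module, and $H$ is reductive.

The scheme-theoretic center of $H$ is diagonalizable, and its weight spaces in $L$ are $H$-submodules. It therefore acts through a single character $\chi$. Since it acts by automorphisms and $[L,L]\neq0$, we have $\chi^2=\chi$. Thus $\chi$ is trivial, and so is the center. It follows that $H$ is a direct product of simple groups of adjoint type. By (\ref{socle}), the Lie algebra of each factor contains $L$. Hence there is only one factor.

Let $T$ be a maximal torus of $H$, let $\Phi$ be its root system, and let $\widetilde H\to H$ be the simply connected cover. Observe that $L$ is a submodule of the adjoint representation $\h$ of $H$. The case $(\Phi,p)=(A_1,2)$ does not occur, because $\mathfrak{pgl}_2$ is then solvable. Two cases remain.

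\smallskip
\fbox{$\Phi$ not special} The differential of $\widetilde H\to H$ has as its kernel the center of $\g(\Phi)$. So its image $J\subset\h$ is isomorphic to $L(\Phi)$. As $J$ is $H$-stable, it is an ideal of $\h$, and it contains $L$ by (\ref{socle}). Thus $L$ is a non-zero ideal of the simple algebra $J$, and $L\cong L(\Phi)$.

\smallskip
\fbox{$\Phi$ special} Let $H'$ be the simply connected group with the dual root system $\Phi^\vee$. There is a special isogeny $H'\to\widetilde H$ (see \cite[\S 7.1]{CGP}). For suitable maximal tori, it maps the long root subgroups isomorphically onto the short root subgroups, and its differential kills the short root vectors. Let $\sigma:H'\to H$ be the composite isogeny, and put $J=\dd\sigma(\g(\Phi^\vee))$.

Again $J$ is an ideal of $\h$, so that
\[
L\subset J\subset \Lie T\oplus\bigoplus_{\delta\text{ short}}\h_\delta.
\]
Since $L$ is $T$-stable and not abelian, it contains a root space $\h_\delta$, and $\delta$ must be short. The Weyl group is transitive on the short roots, so $L$ contains all the short root spaces. These generate $J$, because $\g(\Phi^\vee)$ is generated by its root vectors. Hence $L=J$.

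The long roots of $\Phi^\vee$ form a closed simply laced subsystem $\Sigma$. The corresponding part of the Chevalley basis gives a homomorphism $\g(\Sigma)\to\g(\Phi^\vee)$, and by the above its composition with $\dd\sigma$ maps onto $L$. As $L$ is simple, it is a quotient of $\g(\Sigma_0)$ for some irreducible component $\Sigma_0$ of $\Sigma$. We have $(\Sigma_0,p)\neq(A_1,2)$, since otherwise $\g(\Sigma_0)$ would be nilpotent. The center of $\g(\Sigma_0)$ maps to zero in $L$, and $L(\Sigma_0)$ is simple. Therefore $L\cong L(\Sigma_0)$.
\end{proof}

\section{Step III: Embedding into a Witt--Jacobson algebra}

In the opposite case, we let $\h$ play the role that the subalgebra of elements of non-negative degree has in an algebra of Cartan type. The construction is the usual realization of a Lie algebra on a coinduced algebra (see \cite[Chapter 2]{STR}).

\begin{pro}\label{embedding}
If $L\not\subset\h$, then $\Der L$ embeds into $W(n(L))$.
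\end{pro}
\begin{proof}
Put $n=n(L)$, and let $U$ be the restricted enveloping algebra of $\Der L$. Consider
\[
\mathcal O=\{f\in U^*\mid f(\h U)=0\}.
\]
This is a commutative algebra for the product dual to the coproduct of $U$. The algebra $\Der L$ acts on it by derivations, through $(Df)(u)=f(uD)$.

Choose a basis $D_1,\dots,D_n$ of a complement of $\h$ in $\Der L$. Since $\h$ is a restricted subalgebra, the Poincar\'e--Birkhoff--Witt theorem shows that the monomials $D^a=D_1^{a_1}\cdots D_n^{a_n}$ with $0\leq a_i<p$ give a basis of $U/\h U$. Let $x^{(a)}$ be the dual basis of $\mathcal O$. The coproduct of $D^c$ is $\sum_a\binom{c}{a}D^a\otimes D^{c-a}$, so
\[
x^{(a)}x^{(b)}=\binom{a+b}{a}x^{(a+b)},
\]
where the right side is zero if some $a_i+b_i\geq p$. Hence $\mathcal O\cong F[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$, and we obtain a homomorphism $\Der L\to W(n)$.

If $D$ lies in its kernel, then $f(D)=(Df)(1)=0$ for all $f\in\mathcal O$, so $D\in\h$. The kernel is thus an ideal of $\Der L$ that does not contain $L$. By (\ref{socle}) it is zero.
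\end{proof}

\section{Step IV: Computation of the restricted deformations}

It remains to treat the group schemes attached to the classical algebras.

\begin{pro}\label{classicalgroups}
Let $L$ be classical. Then $G_L$ fails to be rigid if and only if either $p=3$ and $L$ is of type $C_2$, or $p=2$ and $L$ is of type $A_5$, $D_6$ or $E_7$.
\end{pro}
\begin{proof}
We first check that every infinitesimal deformation of $G_L$ has height one. Let $f$ belong to the augmentation ideal $I$ of its Hopf algebra, and write
\[
\Delta f=f\otimes1+1\otimes f+\sum f'\otimes f''\qquad (f',f''\in I).
\]
The $p$-th power of any element of $I$ is divisible by $\tau$, because $G_L$ has height one. Since $\tau^2=0$, it follows that $f^p$ is primitive. So $f^p=\tau g$ for a primitive element $g\in F[G_L]$, that is for a homomorphism $g:G_L\to\mathbb G_a$. As $G_L$ is simple and non-commutative, $g=0$.

Since $L_p=L$, the deformations of $G_L$ therefore correspond to the deformations of $L$ as a restricted Lie algebra. The algebras $L_\varphi$ have no center, so their $p$-mappings are unique when they exist, and are preserved by all isomorphisms. Hence $G_L$ is rigid if and only if $H^2_*(L,L)=0$. Only the types listed in Theorem \ref{main}(b) need to be examined, by Theorem \ref{known}.

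Let $p=3$ and $L=L(C_2)$. The group scheme $\Aut(L)$ is smooth by \cite[Theorem 6.8]{KY}, and its identity component is the adjoint group of type $C_2$ by \cite{STE}. So $\dim\Der L=10=\dim L$, and every derivation is inner. Every cocycle is then restricted, and $H^2_*(L,L)=H^2(L,L)\neq0$.

The cases with $p=2$ are settled by Lemmas \ref{cubic} and \ref{odd} below.
\end{proof}

From now on $p=2$, so that all the non-zero structure constants $N_{\alpha,\beta}$ of a simply laced Chevalley algebra are equal to $1$. The spaces $H^2(L,L)$ are known from \cite{CHE1}. Our task is to decide which classes are restricted, and for this we need explicit cocycles.

\begin{lem}\label{cubic}
If $L$ is of type $A_5$, $D_6$ or $E_7$, then $H^2_*(L,L)\neq0$.
\end{lem}
\begin{proof}
Normalize the scalar product so that $(\delta,\delta)=2$ for all roots. Let $\omega$ be the minuscule fundamental weight $\omega_3$, $\omega_6$ or $\omega_7$ respectively, in Bourbaki's numbering. In all three cases $(\omega,\omega)=3/2$, and $\mu=2\omega$ lies in $Q$. Pairing with $\omega$ gives a grading $L=L_{-1}\oplus L_0\oplus L_1$.

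Let $\Psi$ be the set of roots of degree $1$. For $\alpha,\beta\in\Psi$ we have $(\alpha,\beta)\geq0$, $(\mu,\alpha)=2$ and
\[
(\mu-\alpha-\beta,\ \mu-\alpha-\beta)=2+2(\alpha,\beta).
\]
The roots are the vectors of square length $2$ in $Q$. So $\mu-\alpha-\beta$ is a root if and only if $(\alpha,\beta)=0$. In that case it belongs to $\Psi$ and is orthogonal to $\alpha$ and $\beta$.

We define an alternating cochain $\varphi$ of weight $\mu$. It vanishes if one of its arguments is in $L_0\oplus L_1$, and for $\alpha,\beta\in\Psi$ it is given by
\[
\varphi(e_{-\alpha},e_{-\beta})=
\begin{cases}
e_{\mu-\alpha-\beta}&\text{if }(\alpha,\beta)=0,\\
0&\text{otherwise.}
\end{cases}
\]
In each of the three types $\Psi$ contains orthogonal pairs, so $\varphi\neq0$.

We claim that $\dd\varphi=0$. All the terms of $\dd\varphi$ vanish on a homogeneous triple with at most one member in $L_{-1}$. So we compute $\dd\varphi(e_{-\alpha},e_{-\beta},z)$ for distinct $\alpha,\beta\in\Psi$. If $z\in L_1$, every term is zero. If $z=h_\delta$, the result is $(\mu,\delta)\varphi(e_{-\alpha},e_{-\beta})$, which is zero because $(\mu,\delta)$ is even. Two cases remain.

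\smallskip
\fbox{$z=e_\delta\in L_0$} The result has weight $\gamma=\mu+\delta-\alpha-\beta$, of degree $1$, so we may assume that $\gamma\in\Psi$. It is the sum of the three terms
\[
[e_\delta,\varphi(e_{-\alpha},e_{-\beta})],\qquad
\varphi([e_\delta,e_{-\alpha}],e_{-\beta}),\qquad
\varphi(e_{-\alpha},[e_\delta,e_{-\beta}]).
\]
The first is $e_\gamma$ if $(\alpha,\beta)=0$, and zero otherwise. Since $\alpha-\delta=\mu-\beta-\gamma$, the second is $e_\gamma$ if $(\beta,\gamma)=0$, and zero otherwise. Likewise the third is $e_\gamma$ if $(\alpha,\gamma)=0$, and zero otherwise. Now $\alpha+\beta+\gamma=\mu+\delta$ has square length $8$, so that
\[
(\alpha,\beta)+(\beta,\gamma)+(\alpha,\gamma)=1.
\]
Exactly two of the three terms are therefore non-zero, and they cancel.

\smallskip
\fbox{$z=e_{-\gamma}\in L_{-1}$} The result is the cyclic sum of $[e_{-\gamma},\varphi(e_{-\alpha},e_{-\beta})]$. Its weight $\nu=\mu-\alpha-\beta-\gamma$ has square length $2s$, where $s=(\alpha,\beta)+(\beta,\gamma)+(\alpha,\gamma)$. If $s\geq2$, then $\nu$ is not a weight of $L$. If $s=1$, two terms are equal to $e_\nu$ and the third is zero. If $s=0$, then $\alpha+\beta+\gamma=\mu$ and the sum is $h_\alpha+h_\beta+h_\gamma$. This element acts on each $e_\delta$ by the even integer $(\mu,\delta)$, so it is zero in $L$. The claim is proved.

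\smallskip
Finally, no weight of $\End(L)$ lies in $\mu+2Q$. Indeed, a weight of $\End(L)$ has the form $\delta-\delta'$ with $\delta,\delta'\in\Phi\cup\{0\}$, so its square length is at most $8$. An element of $\mu+2Q$ has square length congruent to $6$ modulo $8$. If $\delta-\delta'\in\mu+2Q$, then $\delta$ and $\delta'$ are thus roots with $(\delta,\delta')=-1$. This gives $(\delta-\delta',\delta)=3$, whereas the elements of $\mu+2Q$ have even scalar product with every root.

In particular there is no non-zero $1$-cochain of weight $\mu$, so $\varphi$ is not a coboundary. Moreover (\ref{weight}) shows that $D_x^\varphi=0$ whenever $x$ is one of the $e_\delta$ or $h_\delta$. Hence $\varphi$ is restricted.
\end{proof}

For the last Lemma we realize $L(D_l)$ in an exterior square, and $L(D_3)$ also as a Hamiltonian algebra. Both realizations are well known; see \cite{CHE2} and \cite{CK} for the deformations of these algebras as ordinary Lie algebras.

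\begin{lem}\label{odd}
If $L=L(D_l)$ with $l\geq3$ odd, then $H^2_*(L,L)=0$.
\end{lem}
\begin{proof}
By Theorem \ref{known}, it suffices to show that the graded space $Z^2/Z^2_*$ has dimension at least $2l$ if $l\geq5$, and at least $20$ if $l=3$.

Let $V$ have a basis $v_i$, for $i\in\{\pm1,\dots,\pm l\}$. We give $v_i$ the weight $\epsilon_i$, where $\epsilon_{-i}=-\epsilon_i$. Any symmetric bilinear form $\beta$ on $V$ makes $\Lambda^2V$ a Lie algebra through
\begin{equation}\label{wedge}
[ab,cd]=\beta(a,c)\,bd+\beta(a,d)\,bc+\beta(b,c)\,ad+\beta(b,d)\,ac.
\end{equation}
This is the bracket $X\beta Y+Y\beta X$ on alternating matrices, and it makes sense over $F[\tau]$ as well.

Take for $\beta$ the symplectic form with $\beta(v_i,v_j)=1$ if $j=-i$, and $0$ otherwise. The element $z=\sum_{i>0}v_iv_{-i}$ is central. Since $l$ is odd, there is a decomposition into ideals
\[
\Lambda^2V=L\oplus Fz.
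\]
Here $L$ is the kernel of $ab\mapsto\beta(a,b)$. It is the algebra $L(D_l)$, with root vectors $v_iv_j$ for $j\neq\pm i$.

The signed permutations of the indices act on $L$ by automorphisms, and so they permute the weight spaces of $Z^2/Z^2_*$. Note also that a non-zero derivation of weight $2\epsilon_j$ is not inner, because $2\epsilon_j$ is not a weight of $L$.

\smallskip
\fbox{$l\geq5$} Deform $\beta$ over $F[\tau]$ by setting $\beta(v_{-1},v_{-1})=\tau$ and keeping its other values on the basis. The coefficient of $\tau$ in (\ref{wedge}) is a cocycle of $\Lambda^2V$. Restricting it to $L$ and projecting its values along $z$, we get $\varphi\in Z^2$ of weight $2\epsilon_1$.

For $x=v_{-1}v_2$ and $y=v_{-2}v_3$ we have $\varphi(x,y)=0$ and $[x,y]=v_{-1}v_3$. By (\ref{obs}),
\[
D_x^\varphi(y)=\varphi(v_{-1}v_2,\,v_{-1}v_3)=v_2v_3\neq0.
\]
As $D_x^\varphi$ has weight $2\epsilon_2$, the cocycle $\varphi$ is not restricted. Hence all the $2l$ weights $2\epsilon_i$ occur in $Z^2/Z^2_*$.

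\smallskip
\fbox{$l=3$} In this case the indices $i,j,k$ range over $\{\pm1,\pm2\}$. Let $A=F[y_i]/(y_i^2)$, with partial derivatives $\partial_i$ and Poisson bracket
\[
\{f,g\}=\sum_i\partial_i f\,\partial_{-i}g.
\]
Let $w$ be the product of the four variables, and let $\int f$ be the coefficient of $w$ in $f$. If $m\in A$ is killed by $\partial_i$ and $\partial_j$, then
\begin{equation}\label{parts}
\int m(\partial_if\,\partial_jg+\partial_jf\,\partial_ig)
=\int\big(\partial_i(mf\partial_jg)+\partial_j(mf\partial_ig)\big)=0.
\end{equation}
In particular $A'=\ker\int$ contains $\{A,A\}$.

We identify $L=\Lambda^2V/Fz$ with $A'/F$ through
\[
v_{-3}v_i\mapsto y_i,\qquad v_iv_j\mapsto y_iy_j,\qquad v_3v_i\mapsto\{y_i,w\}.
\]
This linear bijection preserves brackets. On both sides, the elements of the first kind commute with each other, and so do those of the third kind. The elements of the second kind act in the same way on both sides, since $\{y_iy_j,w\}=0$. Lastly, $[v_{-3}v_i,v_3v_j]=v_iv_j+\beta(v_i,v_j)v_{-3}v_3$ corresponds to $\partial_{-i}\partial_{-j}w$. Under this identification, the monomial $y_{i_1}\cdots y_{i_d}$ has weight $\epsilon_{i_1}+\dots+\epsilon_{i_d}+(d-2)\epsilon_3$.

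Each $\xi_i=y_{-i}\partial_i$ is a derivation of the Poisson bracket. It induces a non-zero derivation of $L$ of weight $-2\epsilon_i$, which is therefore outer. The multiplication $A\otimes A\to A$ is a map of modules over the Lie algebra $A$. So for $i\neq j$ the cup product
\[
\pi_{ij}(f,g)=\xi_i(f)\xi_j(g)+\xi_j(f)\xi_i(g)
\]
is a cocycle of $A$, of weight $2\epsilon_3-2\epsilon_i-2\epsilon_j$.

By (\ref{parts}) we have $\int\pi_{12}(f,g)=0$ and $\int\pi_{i,-i}(f,g)=\int y_iy_{-i}\{f,g\}$. For $i=1,2$, define a $1$-cochain of weight $2\epsilon_3$ by $\lambda_i(f)=(\int y_iy_{-i}f)\,w$. Then the cocycles
\[
\varphi_0=\pi_{12},\qquad \varphi_1=\pi_{1,-1}+\dd\lambda_1,\qquad \varphi_2=\pi_{2,-2}+\dd\lambda_2
\]
take their values in $A'$ and vanish if an argument is constant. Hence they define elements of $Z^2$.

We evaluate (\ref{obs}) on the root vectors $y_k$, for which $\ad y_k=\partial_{-k}$. Since $\lambda_i(y_k)=0$, the term $\dd\lambda_i$ contributes $[\partial_{-k},[\partial_{-k},\lambda_i]]=[\partial_{-k}^2,\lambda_i]=0$. The term $\pi_{ij}$ contributes $[\partial_{-i},y_{-i}\xi_j]=\xi_j$ if $k=i$, and zero if $k\notin\{i,j\}$. Thus
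\[
D^{\varphi_0}_{y_1}=\xi_2,\qquad
D^{\varphi_1}_{y_1}=\xi_{-1},\qquad
D^{\varphi_2}_{y_2}=\xi_{-2},\qquad
D^{\varphi_1}_{y_2}=D^{\varphi_2}_{y_1}=0.
\]
So $\varphi_0$ is not restricted, and neither is any non-trivial linear combination of $\varphi_1$ and $\varphi_2$.

Applying the signed permutations, we see that each of the eight weights $2(\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3)$ occurs in $Z^2/Z^2_*$. Each of the six weights $\pm2\epsilon_1,\pm2\epsilon_2,\pm2\epsilon_3$ occurs at least twice. Therefore $\dim Z^2/Z^2_*\geq 20$.
\end{proof}

\end{document}
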